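\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cT}{\mathcal T}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\conv}{conv}
\newcounter{para}[section]
\renewcommand{\thepara}{\arabic{section}.\arabic{para}}
\newcommand{\para}[1]{\par\bigskip\noindent\refstepcounter{para}\label{#1}{\bf(\thepara)}\quad}
\newcommand{\pr}[1]{(\ref{#1})}
\newcommand{\head}[1]{\par\medskip\noindent{\bf #1:}}
\newcommand{\qed}{\hfill$\Box$\par}

\begin{document}
\title{Smoothable Isolated Toric Singularities}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine which isolated toric singularities $Y$ of dimension $n\ge3$ are
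smoothable. No assumption is made on the canonical class.\\
For $n\ge4$, a smoothing exists if and only if $Y$ has a toric resolution with
fibres of dimension at most one in which no exceptional curve has normal bundle
$\cO(-1)^{n-1}$. For $n=3$, it exists if and only if the canonical modification
of $Y$ has only isolated, smoothable Gorenstein singularities. Both conditions
can be read off from the bounded facets of one lattice polyhedron.\\
The proof also shows that a projective manifold which degenerates to a toric
variety smooth in codimension three degenerates to a toric manifold. As an
application of the criterion, we list the smoothable cones over toric manifolds
of dimension at least three.
\end{abstract}

\tableofcontents

\section{Introduction}

\para{11}
Which toric singularities can be smoothed? In dimension two all of them can,
and Koll\'ar and Shepherd-Barron \cite{KSB} described the smoothing components
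by means of partial resolutions. In dimension at least three, isolated quotient
singularities are rigid \cite{Sch}.

Altmann settled the case of isolated $\Q$-Gorenstein toric singularities of
dimension $n\ge3$. His results, which we will use, are the following.
\begin{itemize}
\item[(A1)]
Such a singularity is rigid if $n\ge4$ or if it is not Gorenstein
(\cite{Al1}, (2.8) and (2.9)).
\item[(A2)]
In the remaining case it is given by a lattice polygon with primitive edges,
placed at height one. It is smoothable if and only if this polygon is a
Minkowski sum of lattice segments and unimodular triangles (\cite{Al2}; see also
\cite{Pe}).
\end{itemize}
Here the space $T^1$ of first order deformations lives in a single degree of the
character lattice. Without the $\Q$-Gorenstein hypothesis it is usually spread
over many degrees. The deformations in one degree, or in the multiples of one
degree, have been described in increasing generality by Altmann and Kastner
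\cite{AK}, by Altmann, Constantinescu and Filip \cite{ACF}, and by Filip
\cite{Fi}. A smoothing may involve several independent degrees, however, so
these results leave the question open.

\para{12}
We answer it for all isolated toric singularities. Let $N$ be a lattice of rank
$n$ with dual $M$, and let $\sigma=\langle a^1,\dots,a^r\rangle\subseteq N_\R$
be a strongly convex $n$-dimensional cone with primitive ray generators $a^i$.
Put $Y:=\Spec\C[\sigma^\vee\cap M]$. This variety is smooth outside its fixed
point $0$ if and only if all proper faces of $\sigma$ are unimodular.

\head{Definition}
Let $P:=\conv(a^1,\dots,a^r)+\sigma$. The cones over the bounded faces of $P$
form the {\em canonical fan} of $\sigma$. The corresponding toric morphism
$Z\to Y$ is the {\em canonical modification}.
\medskip

This morphism is small, and $K_Z$ is $\Q$-Cartier and relatively ample. It is
an isomorphism exactly when $Y$ is $\Q$-Gorenstein.

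\para{13}
Assume that $Y$ is smooth outside $0$. Our main result, Theorem \pr{44}, is the
following.
\begin{itemize}
\item[(1)]
For $n=3$, $Y$ is smoothable if and only if every bounded facet of $P$ has
lattice distance one from the origin, has primitive edges, and is a Minkowski
sum of lattice segments and unimodular triangles.
\item[(2)]
For $n\ge4$, $Y$ is smoothable if and only if
\begin{itemize}
\item[(a)] the vertices of every bounded facet of $P$ form a basis of $N$,
\item[(b)] every bounded face of $P$ of dimension at most $n-3$ lies in
$\partial\sigma$, and
\item[(c)] $a+a'\ne b^1+\dots+b^{n-1}$ for any two adjacent bounded facets
$\conv(a,b^1,\dots,b^{n-1})$ and $\conv(a',b^1,\dots,b^{n-1})$.
\end{itemize}
\end{itemize}
We do not decide smoothability for non-isolated singularities. One step of the
proof does apply to them, and it gives Theorem \pr{32}:
\begin{itemize}
\item[(3)]
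If a projective toric variety is smooth in codimension three and smoothable,
then it has a small toric resolution which deforms to the same generic fibre.
\end{itemize}

\para{14}
As in \cite{KSB}, we lift deformations to a modification whose canonical class
is positive. This is done in \S2. It rests on a convexity argument which extends
Lemma (2.3) of \cite{Al1}. There the function that equals $1$ on all $a^i$ is
linear; here it is concave and piecewise linear. For the cohomology of tangent
sheaves and for locally trivial deformations we follow the approach of Ilten and
Turo \cite{IT} and of Ilten and Robins \cite{IR}. Our Lemma \pr{23} is a local,
dual counterpart of the vanishing theorem for nef divisors in \cite{Ma}. Totaro
\cite{To} used vanishing of this type to prove rigidity of toric Fano varieties.

In \S3 we show that singular points of a locally trivial family, compact
surfaces and curves with normal bundle $\cO(-1)^{n-1}$ all prevent a smoothing.
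In \S4 we show that the remaining exceptional curves can be deformed away.
Examples follow in \S5.

\section{Lifting deformations to a small modification}

\para{21}
We begin with notation and standard facts. The ground field is $\C$, and toric
varieties are normal. We write $\Theta$ for the sheaf of derivations and $D_i$
for the invariant divisor belonging to $a^i$. The part of degree $-R$ of an
$M$-graded space $H$ is denoted by $H(-R)$.

Let $\psi:\sigma\to\R$ be the function that is linear on the cones of the
canonical fan and satisfies $\psi(a^i)=1$ for all $i$. On a maximal cone $F$ it
is given by some $R_F\in M_\Q$. We have $\psi=\min_FR_F$, so $\psi$ is concave.
Moreover, $\langle a^i,R_F\rangle>1$ for $a^i\notin F$.

A {\em simplicial model} is the toric variety of a projective simplicial
refinement of the canonical fan without new rays (cf.\ \cite{CLS}, \S11.1). Both
constructions make sense for arbitrary toric varieties, and they do not change
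the smooth locus.

A {\em formal deformation} over a power series ring $(A,\mathfrak m)$ is a
compatible system of flat deformations $Y_k$ over $A/\mathfrak m^{k+1}$. For
affine $Y$ we put $\cY:=\Spec\varprojlim\Gamma(\cO_{Y_k})$. We call $\cY$ a
{\em smoothing} if $A=\C[[t]]$ and the open set $\cY[1/t]$ is regular. For an
isolated singularity this means that the corresponding arc in the semi-universal
base is not contained in the discriminant. So we get the usual notion of
smoothability (cf.\ \cite{Ar}). A smoothing of a projective variety $Y$ is a flat
projective $\C[[t]]$-scheme $\cY$ with special fibre $Y$ and smooth generic fibre.

Locally trivial deformations of a variety $V$ are glued by exponentials of
vector fields. The obstruction to extending one from $\C[t]/t^k$ to
$\C[t]/t^{k+1}$ lies in $H^2(V,\Theta)$. If it vanishes, the extensions form a
torsor under $H^1(V,\Theta)$. All this commutes with restriction to open subsets
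(cf.\ \cite{IR}, \S2.3).

\para{22}
Let $\pi:Z\to Y$ be a projective birational toric morphism, with $Y$ affine or
projective, which is an isomorphism over the smooth locus $U\subseteq Y$. Let
$(Z_k)$ be a formal deformation of $Z$ over $A$.

Since $R^1\pi_*\cO_Z=0$, the sheaves $\pi_*\cO_{Z_k}$ define a formal deformation
of $Y$, compatibly with base change \cite{Wa}. Since $H^2(Z,\cO_Z)=0$, an ample
line bundle lifts to all $Z_k$. Grothendieck's existence theorem (\cite{EGA},
III.5) then provides a projective morphism
\[
\Pi:\cZ\longrightarrow\cY\qquad\mbox{with}\qquad\Pi_*\cO_\cZ=\cO_\cY
\]
and an ample line bundle $\cL$ on $\cZ$. It also turns compatible systems of
coherent sheaves on the $Z_k$ into coherent sheaves on $\cZ$.

All closed points of $\cY$ and $\cZ$ lie in the special fibres. Hence both
schemes are $A$-flat, normal and Cohen--Macaulay. They are excellent, because the
rings $\C[x_1,\dots,x_e][[t_1,\dots,t_m]]$ are \cite{Va}. The morphism $\Pi$ is an
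isomorphism outside the union $\cE$ of its positive-dimensional fibres.

As $Y$ is normal, a deformation of $Y$ is recovered from its restriction to $U$
by taking the direct image. So, to lift a formal deformation of $Y$ to $Z$, it is
enough to extend its restriction from $U$ to $Z$.

\para{23}
{\bf Lemma:}
{\em Let $\sigma$ be any strongly convex $n$-dimensional cone, let $\pi:Z\to Y$
be a simplicial model, and put $E:=\pi^{-1}(0)$. Then
\[
H^j_E(Z,\cO_Z)=0\ \mbox{ for } j\le n-1,\qquad
H^j_E(Z,\Theta_Z)=0\ \mbox{ for } j\le n-2 .
\]}
{\bf Proof:}
There is an Euler sequence (\cite{CLS}, Theorem 8.1.6)
\[
0\longrightarrow\cO_Z^{\,r-n}\longrightarrow\textstyle\bigoplus_k\cO_Z(D_k)
\longrightarrow\Theta_Z\longrightarrow0 .
\]
So it suffices to show $H^j_E(Z,\cO(D))(-R)=0$ for $j<n$, $R\in M$, and $D=0$ or
$D=D_k$.

The fan of $Z$ triangulates a cross section $B$ of $\sigma$, which is a ball of
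dimension $n-1$. Call the vertex corresponding to $a^i$ {\em low} if
$\langle a^i,R\rangle\le0$, or if $D=D_i$ and $\langle a^i,R\rangle=1$. Call the
other vertices {\em high}. Let $K$ and $S$ be the subcomplexes induced on the low
and on the high vertices, respectively. By \cite{CLS}, Theorem 9.1.3, the map
$H^j(Z,\cO(D))\to H^j(Z\setminus E,\cO(D))$ is, in degree $-R$, the restriction
\[
\tilde H^{j-1}(S,\C)\longrightarrow\tilde H^{j-1}(S\cap\partial B,\C).
\]
The pair $(S,S\cap\partial B)$ is a deformation retract of
$(B\setminus K,\partial B\setminus K)$. Lefschetz duality therefore gives
\[
H^j_E(Z,\cO(D))(-R)\;\cong\;H^{j-1}(B\setminus K,\partial B\setminus K;\C)
\;\cong\;H_{n-j}(B,K;\C).
\]
It remains to see that $K$ is empty or contractible.

The function $g:=R-\psi$ is convex on $B$ and affine on each simplex. It is
negative exactly at the vertices with $\langle a^i,R\rangle\le0$. There is at
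most one further low vertex, and $g$ vanishes there. Let $G$ be the set
$\{g<0\}$, together with that vertex if it exists. Then $G$ is convex, contains
$K$, and is disjoint from $S$. We have $g\ge0$ at the high vertices. So shrinking
the barycentric coordinates at the high vertices to zero, and rescaling, is a
deformation retraction of $G$ onto $K$.
\qed

\para{24}
{\bf Proposition:}
{\em Let $Y$ be a toric variety that is smooth in codimension three, with smooth
locus $U$, and let $\pi:Z\to Y$ be a simplicial model. Then
$H^j(Z,\Theta)\to H^j(U,\Theta)$ is bijective for $j=1$ and injective for $j=2$.
Hence every formal deformation of $U$ over $\C[[t]]$ extends to a locally trivial
one of $Z$.}

\head{Proof}
We pass from $Z$ to $U$ by removing the preimages of the singular orbits one at a
time, starting with the smallest orbits. Such an orbit belongs to a cone $\tau$ of
dimension at least $4$. Over the affine chart of $\tau$, the variety $Z$ is the
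product of a torus with a simplicial model for $\tau$. By \pr{23}, the local
cohomology of $\Theta$ along the removed set vanishes in degrees $j\le2$. This
proves the first claim. The second follows order by order from \pr{21}.
\qed

\para{25}
For the rest of this section let $n=3$, let $Y$ be affine and smooth outside $0$,
and put $U:=Y\setminus\{0\}$. Now we work with the canonical modification $Z$
itself. Its fan is a dissection of a polygon by non-crossing diagonals. We write
$Z_F$ for the chart of a maximal cone $F$. Removing the torus fixed points from
$Z$ and $Z_F$ gives open sets $Z^\circ$ and $Z_F^\circ$.

The fans of $U$, $Z^\circ$ and $Z_F^\circ$ have only cones of dimension at most
two, so we regard them as graphs $\Gamma$. Fix $R\in M$ and put
\[
W_i:=\begin{cases}
N_\C&\mbox{if }\langle a^i,R\rangle\le0,\\
\C\,a^i&\mbox{if }\langle a^i,R\rangle=1,\\
0&\mbox{if }\langle a^i,R\rangle\ge2.
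\end{cases}
\]
Then $H^\bullet(\Theta)(-R)$ is the cohomology of the complex
\begin{equation}\label{cx}
N_\C\longrightarrow\bigoplus_{i\in\Gamma}N_\C/W_i\longrightarrow
\bigoplus_{ij\in\Gamma}N_\C/(W_i+W_j)
\end{equation}
in degrees $0,1,2$. For $U$ this is the dual form of the second $T^1$-formula in
\cite{Al1}, (2.2).

Indeed, the vector fields of degree $-R$ on the chart of a cone $\tau$ form the
space $\bigcap_{a^i\in\tau}W_i$. This defines a sheaf on the fan, whose open sets
are the subfans, and its cohomology is $H^\bullet(\Theta)(-R)$. Regard each
summand of (\ref{cx}) as a constant sheaf on the closure of the corresponding
cone. These sheaves are flasque, and they resolve the given one.

\para{26}
{\bf Lemma:}
{\em\begin{itemize}
\item[(1)] $H^1(Z^\circ,\Theta)\to H^1(U,\Theta)$ is bijective.
\item[(2)] $H^1(Z_F^\circ,\Theta)(-R)=0$ for $R\ne R_F$.
\item[(3)] $H^2(Z^\circ,\Theta)=\bigoplus_FH^2(Z_F^\circ,\Theta)$. If $R_F\in M$
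and $k\ge2$, then the summand $H^2(Z_F^\circ,\Theta)(-kR_F)$ injects into
$H^2(U,\Theta)$.
\end{itemize}}

\head{Proof}
(1) We have to show that a $1$-cocycle $(x_i)$ for the boundary of the polygon
satisfies the condition imposed by a diagonal $ij$. This is clear unless
$\langle a^i,R\rangle\ge1$ and $\langle a^j,R\rangle\ge1$. In that case we claim
that $R\ge2$ at all vertices on one side of the diagonal.

Otherwise, there are $a^k$ and $a^l$ on opposite sides with $R\le1$ at both. They
satisfy a relation
\[
v:=\alpha a^k+\beta a^l=\gamma a^i+\delta a^j
\qquad(\alpha,\beta,\gamma,\delta>0).
\]
No maximal cone contains both $a^k$ and $a^l$, so
$\gamma+\delta=\psi(v)>\alpha+\beta$. This contradicts
$\gamma+\delta\le\langle v,R\rangle\le\alpha+\beta$.

On the side where $R\ge2$, the cocycle is equal to a constant $x\in N_\C$. Then
$x_i$ and $x_j$ are both represented by $x$, as required.

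(2) This is the argument of \cite{Al1}, (2.3). Suppose first that the linear form
$R-R_F$ is positive at some vertex of $F$. The vertices with this property are
those with $R\ge2$. They form a connected subgraph, and each vertex with $R=1$ is
adjacent to it. So every cocycle comes from one $x\in N_\C$. If instead
$R-R_F\le0$ on $F$, then the vertices with $W_i\ne N_\C$ span a proper face of $F$.
Again (\ref{cx}) is exact in the middle.

(3) The sets $Z_F^\circ$ are glued in the pattern of a tree along the affine
charts of the diagonals. So the first claim follows from the Mayer--Vietoris
sequence. For $R=kR_F$ all $W_i$ vanish, and $H^2(\Theta)(-R)=H^1(\Gamma,N_\C)$.
The value of such a class on the boundary cycle of $\sigma$ is the sum of its
values on the boundary cycles of the maximal cones. This gives the second claim.
\qed

\para{27}
{\bf Proposition:}
{\em In the situation of \pr{25}, every formal deformation of $U$ over $\C[[t]]$
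extends to a formal deformation of $Z$ that is locally trivial on $Z^\circ$.}

\head{Proof}
First we locate the obstructions on $Z_F^\circ$. If $R_F\notin M$, then all
locally trivial deformations of $Z_F^\circ$ are trivial by \pr{26}(2), hence
unobstructed.

Let $R_F\in M$. On the invariant affine charts consider the Lie algebras
$\mathfrak g:=\bigoplus_{k\ge1}\Theta(-kR_F)$. We claim that every locally trivial
deformation of $Z_F^\circ$ over $\C[t]/t^m$ is given by a \v Cech cocycle
$\exp(\theta)$ with $\theta$ in $t\,\mathfrak g[t]$. Assume this for some $m$. By
the Baker--Campbell--Hausdorff formula, the obstruction to the next extension is a
cocycle with values in $[\mathfrak g,\mathfrak g]$. If it is a coboundary, then it
is the coboundary of a cochain in $\mathfrak g$, because the \v Cech complex is
$M$-graded. This gives one extension of the required form. The others differ from
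it by classes in $H^1$, and these are represented in $\mathfrak g$ by \pr{26}(2).
The claim follows by induction. We have also seen that all obstructions lie in
$\bigoplus_{k\ge2}H^2(Z_F^\circ,\Theta)(-kR_F)$.

Now suppose that the deformation of $U$ has been extended to $Z^\circ$, locally
trivially, modulo $t^m$. Let $o\in H^2(Z^\circ,\Theta)$ be the obstruction to the
next step. The degrees $kR_F$ are pairwise distinct, since
$\min_i\langle a^i,kR_F\rangle=k$. So each homogeneous component of $o$ lies in a
single summand $H^2(Z_F^\circ,\Theta)(-kR_F)$ with $k\ge2$. As $o|_U=0$, Lemma
\pr{26}(3) gives $o=0$. By \pr{26}(1), the extension can be chosen to agree with
the given one on $U$.

Finally, $Z$ has depth three at its fixed points, so $H^1(Z_F^\circ,\cO)=0$. Hence
the direct image of a deformation of $Z^\circ$ is a flat deformation of $Z$,
compatibly with reduction modulo powers of $t$ (cf.\ \cite{IR}, Appendix A).
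\qed

\section{Obstructions to smoothing}

\para{31}
{\bf Lemma:}
{\em In the situation of \pr{22}, assume that $\pi$ is small and that $\cY$ is a
smoothing.
\begin{itemize}
\item[(1)] $\Pi$ is an isomorphism over $\cY[1/t]$.
\item[(2)] $Z$ is smooth wherever its deformation is locally trivial, and every
isolated singularity of $Z$ is smoothable.
\item[(3)] If $Y$ is affine, then $H^q(\cZ,\mathcal F)$ is killed by a power of
$t$ for all $q\ge1$ and all coherent sheaves $\mathcal F$.
\end{itemize}}

\head{Proof}
A divisor contained in $\cE$ would meet the special fibre in a set of dimension at
least $n-1$, contained in the exceptional locus of $\pi$. So $\cE$ contains no
divisor. Over a regular scheme, the exceptional locus of a birational morphism has
pure codimension one (\cite{EGA}, IV.21.12.12). This proves (1), and (3) follows.

By (1) and excellence, $\hat\cO_{\cZ,z}[1/t]$ is regular for each closed point
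$z\in Z$. So isolated singularities are smoothable. Where the deformation is
locally trivial, this ring is $\hat\cO_{Z,z}[[t]][1/t]$. It is faithfully flat
over $\cO_{Z,z}$, which is therefore regular.
\qed

\para{32}
Together with \pr{24} this already gives

\head{Theorem}
{\em Let $Y$ be a projective toric variety that is smooth in codimension three,
and let $\cY$ be a smoothing of $Y$. Then every simplicial model $Z$ of $Y$ is
smooth. It is the special fibre of a smooth projective $\C[[t]]$-scheme with the
same generic fibre as $\cY$.}

\head{Proof}
Lift the deformation to $Z$ by \pr{24} and \pr{22}, and apply \pr{31}.
\qed

\head{Remark}
Smoothness in codimension two is not enough. The nodal quadric threefold is toric
and smoothable. But the smooth quadric threefold is not a deformation of $\PP^3$,
the only projective toric manifold of dimension three with $b_2=1$.

\para{33}
From now on $Y$ is affine and smooth outside $0$, and $E:=\pi^{-1}(0)$. The next
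lemma will rule out compact surfaces in $E$.

\head{Lemma}
{\em If $Z\to Y$ is a toric resolution that is an isomorphism over
$Y\setminus\{0\}$, then $H^1(Z,\Omega^2_Z)=0$.}

\head{Proof}
In this proof, let the $a^i$ run through all ray generators of the fan of $Z$. We
use the residue sequence (\cite{Od}, \S3.2)
\[
0\to\Omega_Z^2\to\Lambda^2M_\C\otimes\cO_Z\to
\bigoplus_i(a^i)^\perp\otimes\cO_{D_i}\to
\bigoplus_{i<j}\cO_{D_i\cap D_j}\to0 .
\]
The orbit closures occurring here have fans with convex support, so their
structure sheaves have no higher cohomology. Thus $H^1(Z,\Omega^2_Z)$ is computed
from global sections.

Fix a degree $R\in\sigma^\vee\cap M$ and put $\tau:=\sigma\cap R^\perp$. A cocycle
of degree $R$ is a family of elements $m_i\in(a^i)^\perp$, one for each
$a^i\in\tau$, such that
\[
\langle a^i,m_j\rangle+\langle a^j,m_i\rangle=0
\quad\mbox{whenever $a^i$ and $a^j$ span a cone of the fan.}
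\]
It is a coboundary if there is a skew form $\omega\in\Lambda^2M_\C$ with
$\omega(a^i,\cdot)=m_i$ for all these $i$. Such a form exists for the generators of
any single cone in $\tau$, since they are linearly independent.

If $R\ne0$, then $\tau$ is a cone of the fan, and we are done. If $R=0$, we obtain
one form for each maximal cone. The difference of the forms of two adjacent cones
has a hyperplane in its kernel. Being skew, it is zero. So all these forms agree.
\qed

\para{34}
Suppose that $Z\to Y$ is a small toric resolution with $\dim E\le1$. The last
condition says that all cones of dimension at most $n-2$ lie in $\partial\sigma$.
The curves $C\subseteq E$ correspond to the {\em walls}, that is, to the common
facets of two maximal cones $\langle a,b^1,\dots,b^{n-1}\rangle$ and
$\langle a',b^1,\dots,b^{n-1}\rangle$. There are integers $c_j$ with
\[
a+a'=\sum_jc_j\,b^j,\qquad
\mathcal N_{C|Z}=\bigoplus_j\cO(-c_j),\qquad
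K_Z\cdot C=\sum_jc_j-2 .
\]
All $c_j$ are positive. Indeed, the $b^k$ with $k\ne j$ lie in a proper face of
$\sigma$. That face is simplicial, so they span a face of $\sigma$ themselves. A
linear form supporting it is positive on $a$, $a'$ and $b^j$.

Hence $K_Z\cdot C\ge n-3$, with equality exactly when $a+a'=\sum_jb^j$. For
$n\ge4$ it follows that $K_Z$ is ample, so $Z$ is the canonical modification.

\para{35}
{\bf Proposition:}
{\em Let $n\ge4$, let $Y$ be smoothable, and let $Z$ be a simplicial model. Then
$Z$ is smooth, $\dim E\le1$, and no curve in $E$ has normal bundle
$\cO(-1)^{n-1}$.}

\head{Proof}
Lift a smoothing to a locally trivial deformation $(Z_k)$ by \pr{24}. Then $Z$ is
smooth by \pr{31}(2).

The sheaves $\Omega^2_k$ of relative $2$-forms on the $Z_k$ define a vector bundle
$\mathcal F$ on $\cZ$. By \pr{33}, multiplication by $t$ is injective on
$H^2(\cZ,\mathcal F)$. So \pr{31}(3) and the theorem on formal functions give
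\[
\varprojlim H^2(Z_k,\Omega^2_k)=H^2(\cZ,\mathcal F)=0 .
\]
The classes $c_1(\cL|_{Z_k})^2$ form an element of this limit. Hence
$c_1(\cL|_Z)^2=0$ in $H^2(Z,\Omega_Z^2)$. Since $\cL|_Z$ is ample, $Z$ contains no
compact surface. Thus $\dim E\le1$.

Suppose that $C\subseteq E$ has normal bundle $\cO(-1)^{n-1}$. Then
$H^1(\mathcal N_{C|Z})=0$, so $C$ lifts to a compatible system of flat subschemes
$C_k\subseteq Z_k$. They define a closed subscheme $\mathcal C\subseteq\cZ$. Now
\[
H^1(\cZ,\cO_{\mathcal C}\otimes\cL^{-2})=\varprojlim H^1(C_k,\cL^{-2})
\]
is a non-zero free $\C[[t]]$-module. This contradicts \pr{31}(3).
\qed

\section{Existence of smoothings}

\para{41}
We now assume that $n\ge3$ and that the canonical modification $Z$ of $Y$ has the
following properties.
\begin{itemize}
\item[(i)]
If $n\ge4$, then $Z$ is smooth. If $n=3$, then $Z$ has only isolated, smoothable
Gorenstein singularities.
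\item[(ii)]
$\dim E\le1$, and $K_Z\cdot C\ge n-2$ for every curve $C\subseteq E$.
\end{itemize}

Take any formal deformation of $Z$ over a power series ring $A$. By
semicontinuity, the fibres of $\Pi$ have dimension at most one. So quasi-coherent
sheaves on $\cZ$ have no $H^2$. The closed set $\Pi(\cE)$ meets $Y$ at most in
$0$, and its coordinate ring is $\mathfrak m$-adically complete. Hence it is
finite over $A$, and $\cE$ is proper over $A$.

Let $\hat Z\to Z$ be a projective crepant toric resolution. It is the identity for
$n\ge4$. For $n=3$ it comes from unimodular triangulations of the bounded facets
of $P$, and it is an isomorphism outside the singular points.

Vector fields on $Z$ lift to $\hat Z$. To see this for $n=3$, take a non-zero field
of degree $-R$ on $Z_F$ and use the spaces $W_i$ of \pr{25}. Either $R\le0$ on $F$,
or $R=1$ at one vertex of the polygon and $R\le0$ at the others. In both cases
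$R\le0$ at its interior lattice points. So the field is regular along the
exceptional divisors. Consequently, a locally trivial deformation of $Z$ induces a
deformation of $\hat Z$ mapping to it.

\para{42}
{\bf Lemma:}
{\em Consider a locally trivial formal deformation of $Z$ over
$A=\C[[s_1,\dots,s_m]]$ whose Kodaira--Spencer map is onto $H^1(Z,\Theta)$. Then
$\cE$ does not dominate $\Spec A$.}

\head{Proof}
Let $L$ be the fraction field of $A$, and suppose that $\cE_L$ contains an integral
projective curve. Let $\hat\cZ\to\cZ$ be the simultaneous resolution given by
\pr{41} and \pr{22}. It is an isomorphism outside a subset of $\cZ$ that is finite
over $A$. So the normalization $C$ of our curve has a map $f:C\to\hat\cZ$.

Let $\Theta_{\cZ}$ and $\cT$ be the coherent sheaves on $\cZ$ and $\hat\cZ$ defined
by the relative tangent sheaves of the two formal deformations. Put
\[
\mathcal N:=\mbox{coker}\,(\Theta_{C|L}\hookrightarrow f^*\cT).
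\]
We show that $H^1(C,\mathcal N)$ is both non-zero and zero.

\medskip\noindent{\em Step 1: $H^1(C,\mathcal N)\ne0$.}
Let $d$ be the number of geometric components of $C$. Then $\chi(\cO_C)\le d$. As
$\hat Z\to Z$ is crepant, $\det\cT^\vee$ is the pull-back of the line bundle on
$\cZ$ that lifts $K_Z$. Each geometric component specializes to a non-zero
effective $1$-cycle on $E$. By (ii) we get $\deg f^*\cT\le-d(n-2)$. Riemann--Roch
gives
\[
\chi(\mathcal N)=\deg f^*\cT+(n-3)\,\chi(\cO_C)\le-d<0 .
\]

\noindent{\em Step 2: The Kodaira--Spencer classes span $H^1(C,\mathcal N)$.}
Let $\kappa_j\in H^1(\cZ,\Theta_\cZ)$ be the class of $\partial/\partial s_j$. The
deformation is locally trivial and $H^1(\cZ,\cdot)$ is right exact. Hence
$H^1(\cZ,\Theta_\cZ)\otimes_A\C=H^1(Z,\Theta)$. By completeness, the $\kappa_j$
generate $H^1(\cZ,\Theta_\cZ)$ over $A$.

Lifting vector fields to $\hat\cZ$ gives a map from $\Theta_\cZ\otimes L$ to the
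direct image of $\mathcal N$. Its cokernel has finite support. Since there is no
$H^2$, the map $H^1(\cZ,\Theta_\cZ)\otimes L\to H^1(C,\mathcal N)$ is surjective.

\medskip\noindent{\em Step 3: The $\kappa_j$ map to zero.}
Embed $\hat\cZ$ in a projective space over $\Lambda:=\C[x_1,\dots,x_e][[s]]$. Let
$\tilde\cT$ be the sheaf of those $\C$-derivations of $\cO_{\hat\cZ}$ which obey
the chain rule in $x$ and $s$ on $\Lambda$. There is an exact sequence of vector
bundles
\[
0\longrightarrow\cT\longrightarrow\tilde\cT\longrightarrow
\textstyle\bigoplus_j\cO\cdot\partial/\partial s_j\longrightarrow0 ,
\]
and its extension classes are the images of the $\kappa_j$ in $H^1(\hat\cZ,\cT)$.

As $C$ is smooth over $L$, the derivation $\partial/\partial s_j$ of $L$ extends
locally to $\cO_C$. The image of $\Lambda$ in the field $\Gamma(\cO_C)$ is finite
over $A$. So each such extension maps $\Lambda$ into a finite $A$-module. It is
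therefore continuous on $\Lambda$ and obeys the chain rule.

We obtain local sections of $f^*\tilde\cT$ that lift $\partial/\partial s_j$ and
differ by sections of $\Theta_{C|L}$. Hence the image of $\kappa_j$ in
$H^1(C,f^*\cT)$ comes from $H^1(C,\Theta_{C|L})$. It vanishes in
$H^1(C,\mathcal N)$. Together with Step 2, this contradicts Step 1.
\qed

\para{43}
{\bf Proposition:}
{\em Under the assumptions of \pr{41}, $Y$ is smoothable.}

\head{Proof}
Choose a smoothing over $\C[[t]]$ of each maximal chart $Z_F$, taking the trivial
one if $Z_F$ is smooth. The singularities of $Z$ are isolated and
$H^2(Z,\Theta)=0$. So there are no local-to-global obstructions: the map from
deformations of $Z$ to tuples of deformations of the $Z_F$ is formally smooth.

Put $m:=\dim H^1(Z,\Theta)$, which is finite, and $A:=\C[[t,s_1,\dots,s_m]]$. Start
with the universal locally trivial first order deformation of $Z$, with parameters
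$s_j$. By formal smoothness it extends to a formal deformation over $A$ whose
restriction to each $Z_F$ is pulled back from the chosen smoothing. Over $t=0$ this
family satisfies the hypotheses of \pr{42}.

The image of $\cE$ in $\Spec A$ is closed, and by \pr{42} it does not contain
$\{t=0\}$. So it lies in the zero set of some $h\in A\setminus\{0\}$. Choose
$\lambda\in\C^m$ with $h(t,\lambda t)\ne0$, and restrict the family to the line
$s=\lambda t$.

For the restricted family, $\Pi$ is an isomorphism over $t\ne0$. The complete local
rings of $\cZ$ at its closed points are those of the chosen smoothings. Hence
$\cY[1/t]\cong\cZ[1/t]$ is regular.
\qed

\para{44}
We can now put the results of \S\S2--4 together.

\head{Theorem}
{\em Let $Y$ be an affine toric variety of dimension $n\ge3$ that is smooth outside
its fixed point. Then $Y$ is smoothable if and only if its canonical modification
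satisfies {\rm(i)} and {\rm(ii)} of \pr{41}. In terms of $P$, this is condition
{\rm(1)} of \pr{13} for $n=3$, and condition {\rm(2)} for $n\ge4$.}

\head{Proof}
Conditions (i) and (ii) are sufficient by \pr{43}. It remains to prove that they
are necessary and to translate them.

Let $n\ge4$. If $Y$ is smoothable, a simplicial model has the properties listed in
\pr{35}. By \pr{34} it is the canonical modification and satisfies (i) and (ii).
Condition (a) says that $Z$ is smooth, and (b) says that $\dim E\le1$. Given these,
(c) says that $K_Z\cdot C\ge n-2$, again by \pr{34}.

Let $n=3$. A smoothing of $Y$ lifts to $Z$ by \pr{27}. By \pr{31}(2), $Z^\circ$ is
smooth and each $Z_F$ is smoothable. The $Z_F$ are $\Q$-Gorenstein, so (A1) shows
that they are Gorenstein. This is (i). Then (ii) is automatic, because $Z\to Y$ is
small and $K_Z$ is an ample Cartier divisor.

Finally, $Z_F$ is Gorenstein if and only if the corresponding facet of $P$ has
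lattice distance one. In that case it is smooth outside its fixed point if and only
if the edges of the facet are primitive. So (A2) turns (i) into condition (1).
\qed

\para{45}
{\bf Corollary:}
{\em A smoothable isolated toric singularity of dimension at least four has a smooth
semi-universal base space. In particular, it has exactly one smoothing component.}

\head{Proof}
$Z$ is smooth and $H^2(Z,\Theta)=0$, so $Z$ is unobstructed. By \pr{24}, the map
from deformations of $Z$ to deformations of $U$ is formally smooth. Since $Y$ has
depth at least three at $0$, deformations of $U$ and of $Y$ are the same
(\cite{IR}, Appendix A).
\qed

\section{Cones over toric manifolds and examples}

\para{51}
Take $n+1$ generators of $N$ with the single relation $a+a'=\sum_jc_jb^j$, where
all $c_j\ge1$. They define the cone over the rational normal scroll
$S(c_1,\dots,c_{n-1})$. Theorem \pr{44} returns the classical answer: for $n\ge4$
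this cone is smoothable unless the scroll is the Segre variety
$\PP^1\times\PP^{n-2}$. There are no other singular smoothable cones in these
dimensions.

\head{Corollary}
{\em Let $V$ be a projective toric manifold of dimension at least three, and let $H$
be an ample line bundle. The cone $\Spec\bigoplus_{k\ge0}H^0(V,H^k)$ is smoothable
if and only if $(V,H)$ is a projective space with $\cO(1)$, or a rational normal
scroll other than a Segre variety.}

\head{Proof}
Only necessity remains to be shown. The grading is given by an interior lattice point
$e\in\sigma$ on which every primitive inner facet normal of $\sigma$ takes the value
$1$. Assume that the cone is smoothable. If the canonical fan has only one maximal
cone, then $Y=\C^n$ with its usual grading.

Otherwise, note that each wall cuts $\sigma$ in two. So the maximal cones are the
vertices of a tree. Let $F=\langle a,b^1,\dots,b^{n-1}\rangle$ be a leaf, with wall
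$\langle b^1,\dots,b^{n-1}\rangle$. Its other facets are facets of $\sigma$. Let $u$
be the sum of their primitive inner normals. Then
\[
\langle a,u\rangle=0,\qquad\langle b^j,u\rangle=1,\qquad
\langle e,u\rangle=n-1,\qquad
\langle a^i,u\rangle\ge n-1\ \mbox{ for }a^i\notin F .
\]
The point $e$ is a positive integral combination of the generators of a cone of the
fan. There are at least $n-1\ge3$ of these, because $e$ is interior. The values of
$u$ show that all of them lie in $F$.

So $e$ lies in every leaf, and any two leaves meet in a wall. Hence the tree has just
two vertices, and $e=\sum_jb^j$. This is the cone over a scroll with its usual
grading. Condition (c) excludes the Segre variety.
\qed

\para{52}
Apart from cones, there are many smoothable examples with $n\ge4$. Start with a
unimodular cone. Given a cone that satisfies (a), (b) and (c), choose one of its
facets $\langle b^1,\dots,b^{n-1}\rangle$. Let $a$ be the remaining generator of the
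maximal cone containing that facet. Add the ray
\[
a':=c\,(b^1+\dots+b^{n-1})-a\qquad(c\gg0).
\]
It lies beyond the chosen facet and beneath all others. So the enlarged cone again
defines an isolated singularity, and by \pr{34} it satisfies (a), (b) and (c).

Thus every stacked polytope of dimension $n-1$ occurs, up to combinatorial type, as
the cross section of the cone of a smoothable isolated singularity. By (a) and (b),
no other polytope does.

\para{53}
We close with examples of dimension three.

\medskip\noindent{\bf(\thepara.1)}
The cone over $\PP^1\times\PP^1$ with $\cO(p,q)$, $1\le p\le q$, has the generators
\[
a^1=(1,0,0),\quad a^2=(-1,0,p),\quad a^3=(0,1,0),\quad a^4=(0,-1,q).
\]
For $p<q$ the canonical fan has the wall $\langle a^1,a^2\rangle$, which has index
$p$. If $p=1$, both maximal cones are unimodular.

For $p=q$ there is a single bounded facet, with $R_F=(1,1,2/p)$. It has lattice
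distance one only for $p\le2$, and then it is a parallelogram with primitive edges.
Hence the cone is smoothable exactly for $p=1$ and for $p=q=2$.

\medskip\noindent{\bf(\thepara.2)}
Let $\sigma$ be generated by
\[
(1,0,1),\ (1,1,1),\ (0,1,1),\ (-1,0,1),\ (-1,-1,1),\ (0,-1,1),\ (4,2,3).
\]
The singularity is isolated and not $\Q$-Gorenstein. The polyhedron $P$ has two
bounded facets. One is the hexagon formed by the first six points, which is a sum of
three segments. The other is the triangle formed by the first two points and the last
one, which are a basis of $N$. So $Y$ is smoothable.

Now omit $(-1,0,1)$ and $(0,-1,1)$. The singularity is still isolated, and the hexagon
becomes a quadrangle with edge vectors $(0,1)$, $(-1,0)$, $(-1,-2)$ and $(2,1)$. No
proper non-empty subset of these sums to zero. So the quadrangle has no non-trivial
lattice Minkowski decomposition, and the new singularity is not smoothable.

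\end{document}
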